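# The Gan–Gross–Prasad and Ichino–Ikeda conjectures for unitary groups without regularity or temperedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gan–Gross–Prasad and Ichino–Ikeda conjectures for all unitary Eisenstein series on $U_n\times U_{n+1}$ induced from cuspidal representations with generic Arthur parameter. The cuspidal datum need not be regular, and its local components need not be tempered. The new ingredients are a treatment of singular terms in the Jacquet–Rallis trace formulas and the holomorphic continuation of local periods. As an application, we obtain the Ichino–Ikeda formula for Bessel periods of every cuspidal representation with generic parameter, independently of the Ramanujan conjecture.

## 1. Introduction

### 1.1. Arthur parameters and weak base change

**1.1.1.** Building on [Z, BPLZZ, BCZ], Beuzart-Plessis and Chaudouard [BPC] extended the Gan–Gross–Prasad conjecture [GGP] and its refinement [II, Ha] to certain Eisenstein series, and deduced both conjectures for Bessel periods. Their Eisenstein series are subject to two regularity conditions. Their refined formulas also require temperedness at every place, which is an open case of the Ramanujan conjecture. The purpose of this paper is to remove these three hypotheses.

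**1.1.2. Hermitian Arthur parameters.** — Let $E/F$ be a quadratic extension of number fields, with quadratic character $\eta$, and let $\mathbb A$ be the adèle ring of $F$. Put $G_k=\mathrm{Res}_{E/F}\mathrm{GL}_k$ and write $\pi^*$ for the conjugate dual of $\pi$. A *discrete Hermitian Arthur parameter* of $G_k$ is an isobaric sum of distinct conjugate self-dual cuspidal representations $\pi$ for which $L(s,\pi,\mathrm{As}^{(-1)^{k+1}})$ has a pole at $s=1$. By a *Hermitian Arthur parameter* we mean an isobaric sum
$$\Pi_0\boxplus(\Pi_1\boxplus\Pi_1^*)\boxplus(\Pi_2\boxplus\Pi_2^*)\boxplus\cdots,$$
where $\Pi_0$ is discrete Hermitian and the other $\Pi_i$ are **arbitrary** cuspidal representations, normalized to be trivial on the central subgroup $\mathbb R_{>0}$.

A parameter $\Pi$ of $G=G_n\times G_{n+1}$ is a product of two such parameters. We write $\Pi_0$ for the product of the discrete components and number the remaining $\Pi_i$ of both factors from $1$ to $d$. Let $S_\Pi=(\mathbb Z/2\mathbb Z)^t$, where $t$ is the number of cuspidal summands of $\Pi_0$, and let $\mathfrak a_\Pi^*=\mathbb R^d$. For $\lambda\in\mathfrak a_{\Pi,\mathbb C}^*$, we obtain $\Pi_\lambda$ by twisting $\Pi_i$ by $|\det|_E^{\lambda_i}$ and $\Pi_i^*$ by $|\det|_E^{-\lambda_i}$.

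In [BPC], $\Pi$ is called *regular* if neither factor has a repeated summand. It is *$H$-regular* if, in addition, no summand of the first factor is contragredient to a summand of the second.

**1.1.3. Unitary groups.** — For a Hermitian space $h$ of rank $n$, let $U_h=U(h)\times U(h\oplus h_0)$, where $h_0$ is the norm form, and let $U'_h=U(h)$ be the diagonal subgroup. Let $P\subset U_h$ be a parabolic subgroup and $\sigma$ a cuspidal representation of its Levi factor. We say that $\Pi$ is a *weak base change* of $(P,\sigma)$ if $\sigma=\Pi_1\boxtimes\dots\boxtimes\Pi_d\boxtimes\sigma_0$ and $\Pi_0$ is the base change of $\sigma_0$ at almost all split places. We then identify $\mathfrak a_P^*$ with $\mathfrak a_\Pi^*$, and realize $\Sigma_\lambda=\mathrm{Ind}_P^{U_h}(\sigma\otimes\lambda)$ on the usual space $\mathcal A_{P,\sigma}(U_h)$.

### 1.2. The case of Eisenstein series

**1.2.1. Periods.** — Let $\varphi\in\mathcal A_{P,\sigma}(U_h)$ and $\lambda\in i\mathfrak a_\Pi^*$, and let $\Lambda_u^T$ be the truncation operator of Ichino–Yamana [IY2]. The integral of $\Lambda^T_uE(\varphi,\lambda)$ over $[U'_h]$ is an exponential polynomial in $T$ whose purely polynomial part is constant. This constant is the regularized period $\mathcal P_{U'_h}(\varphi,\lambda)$. For $H$-regular $\Pi$ the integral is independent of $T$, so this is the period studied in [BPC].

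**1.2.2. $L$-functions.** — Put $\mathrm{As}'=\mathrm{As}^{(-1)^n}\boxtimes\mathrm{As}^{(-1)^{n+1}}$ and, using completed $L$-functions,
$$\mathcal L(s,\Sigma_\lambda)=(s-\tfrac12)^{-d}\prod_{i=1}^{n+1}L(s+i-\tfrac12,\eta^i)\,\frac{L(s,\Pi_\lambda)}{L(s+\frac12,\Pi_\lambda,\mathrm{As}')}.$$
The function $L(s,\Pi_\lambda,\mathrm{As}')$ is the product of $\prod_{i=1}^dL(s,\Pi_i\times\Pi_i^\vee)$ and of translates of Rankin–Selberg and Asai $L$-functions, which have no zeros on $\Re s=1$. Hence $\mathcal L(\frac12,\Sigma_\lambda)$ is finite and continuous on $i\mathfrak a^*_\Pi$. The local factor $\mathcal L(s,\Sigma_{\lambda,v})$ is defined in the same way, without $(s-\frac12)^{-d}$.

**1.2.3. The Gan–Gross–Prasad conjecture.** —

**Theorem 1.2.3.1.** *Let $\Pi$ be any Hermitian Arthur parameter of $G$ and let $\lambda\in i\mathfrak a_\Pi^*$. The following are equivalent.*

1. *$L(\frac12,\Pi_\lambda)\neq0$, and the pole of $L(s,\Pi_\lambda,\mathrm{As}')$ at $s=1$ has order exactly $d$.*
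2. *For some $h$ and some $(P,\sigma)$ with weak base change $\Pi$, the form $\mathcal P_{U'_h}(\cdot,\lambda)$ is non-zero on $\mathcal A_{P,\sigma}(U_h)$.*

**Remark 1.2.3.2.** For $H$-regular $\Pi$ this is [BPC, Theorem 1.2.3.1]. The condition on the pole is automatic when $\Pi$ is regular, but not in general. For example, take $n=d=1$, $\lambda=0$ and $\Pi_1$ trivial on $\mathbb A^\times$. The pole has order three and the period vanishes, in agreement with the denominator $\zeta_F(1+2\lambda)$ in Hecke's formula.

**1.2.4. The Ichino–Ikeda conjecture.** — When $\sigma_v$ is tempered, the normalized local period is
$$\mathcal P_v^\natural(\varphi_v,\varphi_v')=\mathcal L(\tfrac12,\Sigma_{\lambda,v})^{-1}\int_{U'_h(F_v)}(\Sigma_{\lambda,v}(x)\varphi_v,\varphi'_v)_v\,dx .$$
In general $\sigma_v$ is a standard module with exponents in $(-\frac12,\frac12)$, and the integral may diverge. We shall prove that the normalized expression continues holomorphically in the exponents throughout this range (Theorem 2.2.3.1). This defines $\mathcal P^\natural_v$ in all cases. Global periods and Petersson products are taken for Tamagawa measures, and the local measures factorize the global one.

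**Theorem 1.2.4.1.** *Suppose that the weak base change of $(P,\sigma)$ is a Hermitian Arthur parameter $\Pi$. For all $\lambda\in i\mathfrak a^*_\Pi$ and all non-zero $\varphi=\otimes_v\varphi_v\in\mathcal A_{P,\sigma}(U_h)$,*
$$\frac{|\mathcal P_{U'_h}(\varphi,\lambda)|^2}{(\varphi,\varphi)_{\rm Pet}}=|S_\Pi|^{-1}\mathcal L(\tfrac12,\Sigma_\lambda)\prod_v\frac{\mathcal P^\natural_v(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v}.$$

**Remark 1.2.4.2.** For $\sigma$ everywhere tempered, this is proved in [BPLZZ, BCZ] when $\Pi$ is discrete, and in [BPC, §7.3] when $\Pi$ is $H$-regular. The Fourier–Jacobi analogue [BLX] has hypotheses of the same kind. Defining non-tempered local periods by continuation is a proposal of Ichino and Ikeda [II].

### 1.3. The case of Bessel periods

**1.3.1.** Let $n=m+2r$. Let $\mathcal G=U_m\times U_{n+1}$, its Bessel subgroup $\mathcal B=U_m\ltimes N$ and the character $\psi_{\mathcal B}$ be as in [BPC, §§1.3, 8.1]. For $r=0$ we recover $(U_h,U'_h)$. For a cusp form $\varphi$, put $\mathcal P_{\mathcal B}(\varphi)=\int_{[\mathcal B]}\varphi\psi_{\mathcal B}$. Define $\mathcal L(s,\sigma)$ as in §1.2.2, with $d=0$. Let $\mathcal P^\natural_{\mathcal B,v}$ be the continuation, given by Theorem 2.2.3.1, of the local Bessel period divided by $\mathcal L(\frac12,\sigma_v)$.

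**Theorem 1.3.1.1.** *Let $\sigma$ be a cuspidal representation of $\mathcal G(\mathbb A)$ whose weak base change is a discrete Hermitian Arthur parameter $\Pi$ of $G_m\times G_{n+1}$. For all non-zero $\varphi=\otimes_v\varphi_v\in\sigma$,*
$$\frac{|\mathcal P_{\mathcal B}(\varphi)|^2}{(\varphi,\varphi)_{\rm Pet}}=|S_\Pi|^{-1}\mathcal L(\tfrac12,\sigma)\prod_v\frac{\mathcal P^\natural_{\mathcal B,v}(\varphi_v,\varphi_v)}{(\varphi_v,\varphi_v)_v}.$$

**Remark 1.3.1.2.** The formula was conjectured by Liu [Liu]. For tempered $\sigma$ it is [BPC, Theorem 1.3.6.1]. In the Whittaker case $m=0$, Morimoto [Mo] has already treated non-tempered components by continuation in the exponents.

### 1.4. On the proofs

**1.4.1.** For a singular cuspidal datum, the trace formulas may contain residual terms, and the truncated periods depend on $T$. Boisseau [Bo] has determined all the terms for the Rankin–Selberg period. We do not determine them for the trace formulas. Instead, we construct a central element of the enveloping algebra which removes them and is generically non-zero on the family $\Pi_\lambda$. Regularization by central elements goes back to Kudla–Rallis [KR] and Casselman [Ca]. Test functions vanishing on singular hyperplanes appear in [JLR] and [BPC, §5].

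**1.4.2.** Locally, we continue the relative character identity of [BP2]. Archimedean transfer is available on a dense subspace, so we first need a meromorphic continuation which is continuous in the vectors. We get it from the classical differential equations for matrix coefficients (compare [CM]). The global comparison and the reduction of Bessel periods to corank one follow [BPC].

All three theorems use the endoscopic classification [Mok, KMSW], as does the refined formula of [BPC], and they depend on its inputs.

### 1.5. Organization of the paper

Section 2 collects the results we quote and states the local theorem, which Section 3 proves in corank one. Section 4 treats the spectral contributions. Theorems 1.2.3.1 and 1.2.4.1 are proved in Section 5, and the results on Bessel periods in Section 6.

## 2. Preliminaries

### 2.1. Conventions

**2.1.1.** Measures and unexplained notation are those of [BPC], whose first arXiv version we follow for numbering. Archimedean representations are smooth Fréchet representations of moderate growth, and tensor products are completed. A family of continuous forms on a fixed space is *holomorphic* if its values are. It is then locally equicontinuous, by Banach–Steinhaus. We shall use that, for a domain $D$ and $0\ne q\in\mathcal O(D)$, the ideal $q\mathcal O(D)$ is closed and division by $q$ is continuous on it.

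*General* means outside a suitable closed set of measure zero. For $\lambda\in i\mathfrak a_\Pi^*$, it always implies that neither factor of $\Pi_\lambda$ has a repeated summand.

**2.1.2. Classification.** — An isobaric representation of $G_k(\mathbb A)$ is determined by its components at almost all split places [Ra]. By [Mok, KMSW], a cuspidal representation $\sigma_0$ of a unitary group has an isobaric weak base change $\Pi_0$. If the cuspidal summands of $\Pi_0$ are unitary, then $\Pi_0$ is discrete Hermitian, $\sigma_0$ has multiplicity one, and each $\sigma_{0,v}$ lies in the packet of $\Pi_{0,v}$. Packets are finite and have at most one spherical member for a given hyperspecial subgroup.

### 2.2. Local families

**2.2.1.** Fix a place $v$, and identify groups with their $F_v$-points. Consider a Levi subgroup $\prod_{i=1}^k\mathrm{GL}_{n_i}(K)\times\mathcal G_0$ of $\mathcal G$. Here $K=E_v$ if $v$ is non-split, while $K=F_v$ and $\mathcal G_0=1$ if $v$ is split. Irreducible tempered representations $\rho_i$ of the factors define a *family*
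$$\Sigma_z=\mathrm{Ind}\big(\rho_1|\det|_K^{z_1}\boxtimes\dots\boxtimes\rho_k|\det|_K^{z_k}\boxtimes\rho_0\big),\qquad z\in\Omega=\{z\in\mathbb C^k:|\Re z_i|<\tfrac12\}.$$
We realize $\Sigma_z$ and $\Sigma_z^\vee$ on fixed spaces $V$ and $V^\vee$. Let $\Pi_z$ be induced from the base change of the inducing data. It is irreducible and generic on $\Omega$. The bound for tempered coefficients (see [Sun] for smooth vectors) and Kostant's convexity theorem give
$$|\langle\Sigma_z(g)\varphi,\varphi^\vee\rangle|\le\nu(\varphi)\nu(\varphi^\vee)\,\Xi(g)\max_we^{\langle w\Re z,X(g)\rangle}.\tag{2.1}$$
Here $\nu$ denotes continuous seminorms, $\Xi$ is Harish-Chandra's function, $X(g)$ is the Cartan projection, and $w$ runs over the Weyl group.

**2.2.2. Packets.** — Standard modules with exponents in $(-\frac12,\frac12)$ are irreducible. For $p$-adic unitary groups see [GI, §9] and [He]; the adjoint $L$-factor is regular at $1$. For real groups this follows from the integrality condition for reducibility in [SV]. In particular, $\Sigma_z$ is irreducible for $z\in\Omega$ if $v$ splits or if no $z_i$ is purely imaginary.

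Suppose $r=0$. Fix $\rho_1,\dots,\rho_k$ and the parameter of $\rho_0$, and let the local Hermitian space $h$ and $\rho_0$ vary. We get a finite *packet of families*. If the purely imaginary coordinates of $z\in\Omega$ are general, its members $\Sigma_z$ are irreducible and inequivalent, and they exhaust the packets of the groups $U_h$ with base change $\Pi_z$.

By §2.1.2 and the bound of [JS], the local components of our cuspidal representations are such standard modules. Induction in stages therefore gives $\Sigma_{\lambda,v}=\Sigma_{z(\lambda)}$, with $z(\lambda)\in\Omega$ affine in $\lambda$. At a non-split place, the imaginary coordinates of $z(\lambda)$ are among the $\lambda_i$, each occurring at most once. So the preceding description of the packets applies for general $\lambda$.

**2.2.3. Local periods.** — For imaginary $z$, let $\alpha_z(\varphi,\varphi^\vee)$ be the integral of $\langle\Sigma_z(b)\varphi,\varphi^\vee\rangle\psi_{\mathcal B}(b)$ over $\mathcal B$. For $r>0$ it is regularized by continuous extension to tempered functions [BP1, Proposition 7.1.1]. It is continuous in $(z,\varphi,\varphi^\vee)$. Put
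$$\alpha_z^\flat=L(\tfrac12,\Pi_z)^{-1}\alpha_z .$$

**Theorem 2.2.3.1.** *The forms $\alpha^\flat_z$ extend to a holomorphic family of continuous bilinear forms on $\Omega$, equivariant under $\mathcal B$ in each variable. Either this family is identically zero, or $\alpha_z^\flat\ne0$ for every $z\in\Omega$.*

In the second case we call the family *distinguished*. The factor $L(\frac12,\Pi_z)/\mathcal L(\frac12,\Sigma_z)$ has no zero or pole on $\Omega$. Its product with $\alpha_z^\flat(\varphi,(\cdot,\varphi')_v)$ is the normalized period of the introduction. For normalized unramified data this period equals $1$, by continuation of [Ha, Theorem 2.12] and [Liu, Theorem 2.2].

### 2.3. The Jacquet–Rallis comparison

**2.3.1. Local results.** — Let $r=0$. Viewing $\Sigma_z(f^h)$ as an element of $V\otimes V^\vee$, put $J_z(f^h)=\alpha_z(\Sigma_z(f^h))$, and define $J_z^\flat$ similarly. Let $I_{\Pi_z}$ be the local relative character of [BPC, §7.3.2], recalled in §3.1. We use three facts.

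(a) An irreducible tempered representation has a non-zero local period if and only if it has a non-zero $U'_h$-invariant functional. As $h$ varies, exactly one representation with a given tempered parameter has this property [BP1].

(b) There are constants $\kappa_h\neq0$ such that $f$ and $f^h$ are transfers if and only if $I_{\mathrm{BC}(\pi)}(f)=\kappa_hJ_\pi(f^h)$ for all tempered $\pi$ with this property. For a global $h$, the product of these constants over a large finite set of places is $1$. See [BP2, Theorem 5.4.1] and [BPLZZ, Lemma 4.9].

(c) The elements admitting a transfer are dense in $\mathcal S(G)$ and in $\bigoplus_h\mathcal S(U_h)$. At a finite place, all elements admit one [Z, Xue].

**2.3.2. Global results.** — Let $H=G_n\subset G$ be the diagonal subgroup and $G'=\mathrm{GL}_n\times\mathrm{GL}_{n+1}\subset G$. The trace formulas are absolutely convergent sums $I=\sum_\chi I_\chi$ and $J^h=\sum_\chi J^h_\chi$ over cuspidal data. For transfers one has $I(f)=\sum_hJ^h(f^h)$; see [CZ] and [BPC, §7.1.7].

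Let $K_{f,\chi}$ be the $\chi$-part of the automorphic kernel and $\Lambda^T_r$ the truncation operator of [IY1]. For **every** $\chi$, the integrals
$$\int_{[U'_h]^2}K_{f^h,\chi}\Lambda^T_u\qquad\text{and}\qquad\int_{[H]}\Lambda_r^T\Big(\int_{[G']}K_{f,\chi}(\cdot,g)\eta_{G'}(g)\,dg\Big)\tag{2.2}$$
differ by $o(1)$ from exponential polynomials, as $T\to\infty$ in the sufficiently positive cone. The purely polynomial parts are the constants $J_\chi^h(f^h)$ and $I_\chi(f)$. See [BPC, §§3.3.5, 4.1.8] and [BCZ, Theorem 3.3.9.1].

## 3. Continuation of local periods in corank one

In this section $v$ is fixed, $r=0$, $U=U_h$ and $U'=U'_h$.

### 3.1. The linear side

**3.1.1.** Let $N_G$ be the standard maximal unipotent subgroup of $G$, and $\mathcal M$ the product of the two mirabolic subgroups. Primes denote intersections with $G'$. Jacquet's integrals realize $\Pi_z$ and $\Pi_z^\vee$, holomorphically in $z$, in Whittaker models for opposite characters. Put
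$$\langle W,W^\vee\rangle=\int_{N_G\backslash\mathcal M}WW^\vee,\qquad\beta_z(W^\vee)=\int_{N_G'\backslash\mathcal M'}W^\vee\eta_{G'},$$
$$Z_z^\flat(W)=\Big(L(\tfrac12+s,\Pi_z)^{-1}\int_{N_H\backslash H}W|\det|^s\Big)_{s=0}.$$
Define $I_z^\flat(f)=(Z_z^\flat\otimes\beta_z)(\Pi_z(f))$, the duality being given by $\langle\cdot,\cdot\rangle$. For imaginary $z$ this is $I_{\Pi_z}(f)/L(\frac12,\Pi_z)$.

**Proposition 3.1.1.1.** *The $I^\flat_z$ form a holomorphic family of continuous distributions on $\Omega$, and none of them is zero.*

*Proof.* We use the gauge estimates for Whittaker functions, which are locally uniform in $z$ [BP3, §§2.6–2.7, 3.3]. They give convergence of the pairing and of $\beta_z$ whenever all the numbers $1\pm\Re z_i\pm\Re z_j$ are positive. Both are therefore holomorphic on $\Omega$. Neither vanishes, because the Kirillov model contains all smooth equivariant functions of compact support modulo $N_G$ [GK, J2, Ke]. The pairing is $G$-invariant for imaginary $z$, hence on $\Omega$. So it is a nowhere vanishing holomorphic multiple of the canonical pairing.

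The quotient defining $Z_z^\flat$ is jointly holomorphic in $(s,z)$ for large $\Re s$. For fixed $z$ it is entire in $s$, and at each $s$ it is a non-zero continuous functional [JPSS, J1]. By Hartogs' lemma it is holomorphic on $\mathbb C\times\Omega$. This proves holomorphy of $I_z^\flat$. Non-vanishing follows from the irreducibility of $\Pi_z$. ∎

### 3.2. Archimedean meromorphic continuation

**3.2.1.** At any place, $\Xi(x)\|x\|^\varepsilon$ is integrable on $U'$ for small $\varepsilon>0$ [BP1, Lemma 6.5.1]. By (2.1), $\alpha_z$ is holomorphic for small $\Re z$.

**Proposition 3.2.1.1.** *If $v$ is Archimedean, there is a polynomial $q\neq0$ such that $q(z)\alpha_z$ extends to a holomorphic family of continuous forms on $\Omega$.*

*Proof.* Use the Cartan decomposition of $U'$, with split torus contained in that of $U$. Divide the positive chamber of $U'$ into finitely many simplicial cones, each lying in a closed chamber of $U$. Let $Y_1,\dots,Y_p$ generate one of them. For $I\subset\{1,\dots,p\}$, put
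$$M_I(s,z;\varphi,\varphi^\vee)=\int_{\mathbb R_+^I}e^{-\sum s_it_i}\big\langle\Sigma_z(e^{\sum t_iY_i})\varphi,\varphi^\vee\big\rangle\,dt .$$
This converges for $z\in\Omega$ when all $\Re s_i$ are large. The Cartan Jacobian is a finite combination of exponentials. Up to integrations over a compact group, $\alpha_z$ is thus a finite combination of values $M_I(s^0,z)$, and each of these integrals converges near $(s^0,0)$.

We claim that, for any $R$, some product $Q(s,z)$ of non-zero affine forms makes $QM_I$ holomorphic on $D=\{\Re s_i>-R\}\times\Omega$, continuously in the vectors. We argue by induction on $|I|$, the empty case being clear.

Fix $j\in I$. Let $\mathfrak m$ be the centralizer of $Y_j$ in $\mathfrak u=\mathrm{Lie}(U)_{\mathbb C}$, and $\bar{\mathfrak n}$ the sum of its negative eigenspaces. The Harish-Chandra homomorphism $\gamma:\mathcal Z(\mathfrak u)\to\mathcal Z(\mathfrak m)$ satisfies $\zeta-\gamma(\zeta)\in\bar{\mathfrak n}\,\mathcal U(\mathfrak u)$. Taking a product over the complex Weyl group gives a monic $b\in\mathcal Z(\mathfrak u)[x]$ with $(\gamma b)(Y_j)=0$. Its specialization $b(x,z)$ on $\Sigma_z$ is a product of affine forms. We get
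$$b(Y_j)=\sum_lX_lu_l,\qquad u_l\in\mathcal U(\mathfrak u),$$
where $X_l$ has restricted root $-\beta_l$ and $\beta_l(Y_j)>0$. Since the cone lies in one chamber, $\beta_l(Y_i)\ge0$ for all $i$.

Move $X_l$ across the torus element and onto $\varphi^\vee$, and integrate by parts in $t_j$. Writing $\beta_l$ also for the vector $(\beta_l(Y_i))_i$, we obtain
$$b(s_j,z)M_I(s,z;\varphi,\varphi^\vee)=-\sum_lM_I(s+\beta_l,z;u_l\varphi,X_l\varphi^\vee)+\sum_ap_a(s_j,z)M_{I\setminus\{j\}}(s,z;Y_j^a\varphi,\varphi^\vee),$$
where the $p_a$ are polynomials. The operators on the vectors are continuous and holomorphic in $z$. This identity lowers the bound on $\Re s_j$ by a fixed positive amount and leaves the other bounds unchanged. Iterating, for each $j$, proves the claim.

Choose $R$ with $(s^0,0)\in D$. Suppose an affine factor of $Q$ vanishes at $(s^0,0)$. As $M_I$ is holomorphic near this point, $QM_I$ vanishes on an open part of the corresponding hyperplane. Since $D$ is convex, it vanishes on the whole intersection of the hyperplane with $D$, and the factor can be removed. We may therefore assume $Q(s^0,0)\ne0$. Restricting to $s=s^0$ finishes the proof. ∎

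### 3.3. Proof of Theorem 2.2.3.1 for $r=0$

**3.3.1.** We may assume that $\alpha_z$ is not identically zero. For general imaginary $z$, the representation $\Sigma_z$ is then irreducible and $\alpha_z\neq0$. By §2.3.1(b) and continuity, transfers satisfy
$$I_z^\flat(f)=\kappa_hJ_z^\flat(f^h)\tag{3.1}$$
for all imaginary $z$. So $J_z^\flat(f^h)$ extends holomorphically to $\Omega$ whenever $f^h$ has a transfer.

At a finite place this covers every $f^h$. At an Archimedean place, Proposition 3.2.1.1 gives a continuous map $f^h\mapsto qJ^\flat(f^h)\in\mathcal O(\Omega)$. It sends a dense subspace, and hence the whole space, into the closed ideal $q\mathcal O(\Omega)$. In both cases $J^\flat_z$ is a holomorphic family of distributions, and **(3.1) holds throughout $\Omega$**.

**3.3.2.** Let $\varphi,\varphi^\vee$ be finite under the maximal compact subgroup. Then $\varphi\otimes\varphi^\vee\in\mathrm{End}(V_0)$, for a finite sum $V_0$ of isotypic subspaces. Suppose $\Sigma_{z_0}$ is irreducible. By the density theorem, there are test functions $f_i$ with $\Sigma_z(f_i)\in\mathrm{End}(V_0)$ for all $z$, which give a basis at $z_0$. By Cramer's rule, $\alpha^\flat_z(\varphi,\varphi^\vee)$ is a combination of the $J_z^\flat(f_i)$ with coefficients meromorphic on $\Omega$ and regular at $z_0$. It is therefore meromorphic on $\Omega$, with poles only where $\Sigma_z$ is reducible.

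By §2.2.2, the polar divisor lies in $\bigcup_i\{\Re z_i=0\}$. By the open mapping theorem, each irreducible component must be a hyperplane $\{z_i=c\}\cap\Omega$ with $c$ imaginary. Such a hyperplane meets $i\mathbb R^k$, near which $\alpha_z^\flat$ is holomorphic. So there are no poles.

At an Archimedean place, the closed ideal argument of §3.3.1 extends this to all smooth vectors, with continuity. Equivariance follows by analytic continuation. Finally, for each $z\in\Omega$, Proposition 3.1.1.1 and §2.3.1(c) give a transferable $f$ with $I^\flat_z(f)\neq0$. By (3.1), $\alpha^\flat_z\neq0$. ∎

Applying §2.3.1(a) at a general imaginary point, we see that each packet of families contains exactly one distinguished family.

## 4. Singular contributions to the Jacquet–Rallis trace formulas

Fix a Hermitian Arthur parameter $\Pi$. Let $W_\Pi$ be the group of signed permutations, within each factor of $G$, that fix $(\Pi_1,\dots,\Pi_d)$, where a sign change acts by $*$. It acts on $i\mathfrak a^*_\Pi$, which carries the measure of $i\mathfrak a_P^*$.

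### 4.1. Truncated periods and central elements

**4.1.1.** We treat together the pair $(U_h,U_h')$, with the Eisenstein series of $\Sigma_\lambda$, and the pair $(G,H)$, with those of $\Pi_\lambda$. Let $\mathcal P^T$ be the truncated period, and $\mathfrak b$ the vector space containing $T$. The form $\mathcal P^T$ is continuous on functions of uniform moderate growth, locally uniformly in $T$ ([BPC, Proposition 3.3.3.1], [BCZ, Proposition 3.3.2.1]). We need the following form of a computation of [IY1, IY2].

**Lemma 4.1.1.1.** *There are an integer $e$, finitely many non-zero $\varrho_i\in\mathfrak b^*$ and linear maps $u_i:\mathfrak a_\Pi^*\to\mathfrak b^*$ with the following property. For all $\varphi$ and $\lambda\in i\mathfrak a_\Pi^*$, the function $F(T)=\mathcal P^T(E(\varphi,\lambda))$ has the form*
$$F(T)=F_0+\sum_ip_i(T)e^{\langle\varrho_i+u_i(\lambda),T\rangle},\qquad F_0\in\mathbb C,\quad\deg p_i<e.\tag{4.1}$$

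*Proof.* Use the formula for the variation of the truncation parameter, as in [BPC, proof of Proposition 3.5.3.1] and [BCZ, proof of Proposition 5.1.4.1]. It expresses $F(T+T')$ through constant terms along the parabolic subgroups $R$ occurring in the truncation. For imaginary $\lambda$, these constant terms are finite sums of eigenfunctions of the split center. So $F(T+T')$ is a combination, with coefficients independent of $T'$, of integrals
$$\int\Gamma_R(X,T')e^{\langle\varrho_R+w\lambda,X\rangle}dX .$$
Here $\Gamma_R$ is Arthur's compactly supported function, and $\varrho_R$ is the difference of the half sums of roots in ranks $n+1$ and $n$.

The form $\varrho_R$ is non-zero on each fundamental coweight: for a maximal parabolic subgroup it corresponds to $|\det|^{\pm1/2}$ on a linear block. By [Ar, Lemma 2.2], the integral is thus a constant plus an exponential polynomial of bounded degree. The exponents of the latter are the restrictions of $\varrho_R+w\lambda$ attached to proper parabolic subgroups containing $R$, and their real parts are non-zero. ∎

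We enlarge the list by the pairs $(\varrho_i,-u_i)$, so that $\overline F$ also has the form (4.1).

**4.1.2.** Choose $Y\in\mathfrak b$ with all $\langle\varrho_i,Y\rangle\ne0$, and $\omega\in C_c^\infty(\mathfrak b)$ of integral $1$. Put $\ell_i(\lambda)=\langle\varrho_i+u_i(\lambda),Y\rangle$ and
$$(A_jF)(T)=\int F(T+T')\,(-\partial_Y)^j\omega(T')\,dT'.$$
For smooth $F$ we have $A_jF=A_0\partial_Y^jF$. Hence, if $\sum_jc_jx^j$ is divisible by $\prod_i(x-\ell_i(\lambda))^e$, every $F$ of the form (4.1) satisfies
$$\sum_jc_jA_jF=c_0F_0.\tag{4.2}$$
The product itself has non-zero constant coefficient for imaginary $\lambda$. Applying (4.2) to it shows that $\mathcal P_{U_h'}(\varphi,\lambda)$ is continuous in $(\varphi,\lambda)$.

Let $\mathcal Z$ be the center of the Archimedean enveloping algebra of $U_h$ or $G$. An element $\zeta\in\mathcal Z$ acts on $\Sigma_\lambda$ or $\Pi_\lambda$ by a polynomial $\zeta(\lambda)$. We call $\zeta$ *non-degenerate* if this polynomial is not zero. We write $\zeta f$ for its action on test functions.

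**Lemma 4.1.2.1.** *There are $\zeta_0,\dots,\zeta_N\in\mathcal Z$, with $\zeta_0$ non-degenerate, such that $\sum_j\zeta_j(\lambda)A_jF=\zeta_0(\lambda)F_0$ for all $\lambda\in i\mathfrak a^*_\Pi$ and all $F$ of the form (4.1).*

*Proof.* The infinitesimal character is an injective affine function of $\lambda$ followed by a quotient by a finite group. So $\mathbb C[\lambda]$ is integral over the image of $\mathcal Z$. Each $\ell_i$ is a non-zero element of this domain, so a monic equation of least degree for $\ell_i$ has non-zero constant coefficient. Multiply the $e$-th powers of these equations, lift the coefficients to $\mathcal Z$, and apply (4.2). ∎

We shall use two more observations.

(i) A set of infinitesimal characters contained in a variety of dimension less than $d$ is annihilated by a non-degenerate element. Indeed, our family has dimension $d$.

(ii) If an exponential polynomial tends to a constant $c$ along all rays of an open cone, its purely polynomial part is $c$. To see this, restrict to a ray that separates the exponents from one another and from zero.

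### 4.2. The unitary side

**4.2.1.** Let $(P,\sigma)$ have weak base change $\Pi$, and let $\chi$ be its cuspidal datum. Summing over an orthonormal basis of $\mathcal A_{P,\sigma}(U_h)$, put
$$J_\sigma^h(\lambda,f)=\sum_\varphi\mathcal P_{U'_h}(\Sigma_\lambda(f)\varphi,\lambda)\,\overline{\mathcal P_{U'_h}(\varphi,\lambda)}.$$
By §4.1.2, this is continuous in $\lambda$ and $f$.

**Theorem 4.2.1.1.** *Fix a level. There is a non-degenerate $\zeta$ such that, for all Schwartz functions $f$ of this level,*
$$J^h_\chi(\zeta f)=|W_\Pi|^{-1}\int_{i\mathfrak a_\Pi^*}\zeta(\lambda)J^h_\sigma(\lambda,f)\,d\lambda,$$
*the integral being absolutely convergent.*

*Proof.* In Langlands' expansion of $K_{f,\chi}$, the terms induced from residual representations are integrals of dimension less than $d$. These residual representations have only finitely many infinitesimal characters. Indeed, each is a subquotient of a representation induced from some $w\sigma\otimes\mu$ with $\mu$ real [MW, VI.1]. Unitarity at an unramified place bounds $\mu$, so the lowest $K_\infty$-types lie in a finite set [Vo]. For a fixed level and $K_\infty$-type, the discrete spectrum attached to $\chi$ is finite-dimensional [MW, VI.1].

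By (i), a non-degenerate $\zeta'$ kills these terms. Assume from now on that $f$ is a multiple of $\zeta'$. The remaining terms are Weyl conjugates of $(P,\sigma)$, and the stabilizer of $\sigma$ is $W_\Pi$. By the functional equation of Eisenstein series, the function $F_f(T_1,T_2)=(\mathcal P^{T_1}\otimes\mathcal P^{T_2})(K_{f,\chi})$ equals
$$|W_\Pi|^{-1}\int_{i\mathfrak a_\Pi^*}\sum_\varphi\mathcal P^{T_1}(E(\Sigma_\lambda(f)\varphi,\lambda))\,\overline{\mathcal P^{T_2}(E(\varphi,\lambda))}\,d\lambda .$$
The convergence is absolute and locally uniform in $(T_1,T_2)$. As in [BPC, §3.5.7], this follows from the majorization [BCZ, Lemma 2.10.2.1], which holds for all cuspidal data.

Applying Lemma 4.1.2.1 in both variables gives
$$\sum_{j,k}(A_j\otimes A_k)F_{\zeta_j\zeta_kf}(T_1,T_2)=|W_\Pi|^{-1}\int_{i\mathfrak a_\Pi^*}\zeta_0(\lambda)^2J_\sigma^h(\lambda,f)\,d\lambda.\tag{4.3}$$
Let $T_1\to\infty$. After $\mathcal P^{T_2}$ is applied, the kernel is a Schwartz function of its first variable. By [BPC, Proposition 3.3.3.1(2)], $F_f(T_1,T_2)$ therefore tends to the first integral $F_f(T_2)$ of (2.2), locally uniformly in $T_2$.

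Since $A_j$ kills constants for $j>0$, the left side of (4.3) tends to $\sum_kA_kF_{\zeta_0\zeta_kf}(T_2)$. By §2.3.2, this is asymptotic to an exponential polynomial whose purely polynomial part is $J_\chi^h(\zeta_0^2f)$. The right side of (4.3) is constant. Observation (ii) proves the theorem with $\zeta=\zeta_0^2\zeta'$. ∎

### 4.3. The linear side

**4.3.1.** Let $(M,\pi)$ represent the cuspidal datum $\chi_0$ of $\Pi$. Let $L\supset M$ be obtained by merging the blocks of $\Pi_i$ and $\Pi_i^*$ for each $i\geq1$. Let $J(\xi,\varphi,\lambda)$ be the corresponding intertwining period [BPC, §4.1.4], and $W(\varphi,\lambda)$ the Whittaker function of $E(\varphi,\lambda)$. Write $Z^{\rm RS}$ for the global Rankin–Selberg integral. For general $\lambda$, put
$$I_\Pi(\lambda,f)=\sum_\varphi Z^{\rm RS}\big(0,W(\Pi_\lambda(f)\varphi,\lambda)\big)\,\overline{J(\xi,\varphi,\lambda)}.$$

**Theorem 4.3.1.1.** *There is a non-degenerate $\zeta$ such that, for all Schwartz functions $f$,*
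$$I_{\chi_0}(\zeta f)=|S_\Pi|^{-1}|W_\Pi|^{-1}\int_{i\mathfrak a_\Pi^*}\zeta(\lambda)I_\Pi(\lambda,f)\,d\lambda,$$
*the integral being absolutely convergent.*

*Proof.* Chaudouard's expansion [Ch, Theorem 7.2.4.1 and §7.3], normalized as in [BPC, §4.1.8], reads
$$\int_{[G']}K_{f,\chi_0}(x,g)\eta_{G'}(g)\,dg=\sum_{(M_1,L_1,\pi_1)}\frac{2^{-\dim\mathfrak a_{L_1}}}{n(M_1)}\int_{i\mathfrak a_{M_1}^{L_1,*}}\mathcal I_{L_1,\pi_1}(x,f,\lambda)\,d\lambda.\tag{4.4}$$
Here $M_1$ is a standard Levi subgroup, and $n(M_1)$ is the number of parabolic subgroups with Levi factor $M_1$. The group $L_1$ is obtained by merging disjoint pairs of blocks of equal size, and $\pi_1$ is discrete with cuspidal support $\chi_0$. The sum is finite.

The integrands are relative characters built from Eisenstein series and intertwining periods, and they are invariant under Weyl conjugation of the data. The integrals converge absolutely, with bounds polynomial in $\|x\|$ and continuous in $f$ [Ch, §7.2]. By the Sobolev inequality, they converge in a space of functions of uniform moderate growth.

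Consider a non-zero term. For general $\lambda$, the representation induced from $\pi_1\otimes\lambda$ has a non-zero $(G'(\mathbb A),\eta_{G'})$-equivariant form. It is therefore conjugate self-dual, as one sees at split places. So the two blocks in each pair are conjugate dual to each other.

Since $\Pi_0$ is multiplicity free, one can form at most $d$ disjoint conjugate dual pairs from the summands of $\Pi$, and removing $d$ such pairs leaves $\Pi_0$. Thus $L_1$ has at most $d$ pairs, with equality only if the triple is conjugate to $(M,L,\pi)$. By (i), a non-degenerate $\zeta'$ kills all the other terms.

The stabilizer of $(M,L,\pi)$ is $W_\Pi$, so there are $n(M)/|W_\Pi|$ standard conjugates. Also $|S_\Pi|=2^{\dim\mathfrak a_L-d}$, and the measure on $i\mathfrak a_M^{L,*}$ is $2^d$ times that on $i\mathfrak a_\Pi^*$. For $f$ a multiple of $\zeta'$, the expression (4.4) therefore becomes
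$$\Phi_f=|S_\Pi|^{-1}|W_\Pi|^{-1}\int_{i\mathfrak a_\Pi^*}\mathcal I_{L,\pi}(\cdot,f,\lambda)\,d\lambda .$$
For general $\lambda$, the integrand is the Eisenstein series of the smooth vector $\sum_\varphi\overline{J(\xi,\varphi,\lambda)}\,\Pi_\lambda(f)\varphi$. By [IY1, Theorem 1.1], its regularized period equals its Rankin–Selberg integral, which is $I_\Pi(\lambda,f)$. Lemma 4.1.2.1 gives
$$\sum_jA_j\big(T\mapsto\mathcal P^T(\Phi_{\zeta_jf})\big)=|S_\Pi|^{-1}|W_\Pi|^{-1}\int_{i\mathfrak a_\Pi^*}\zeta_0(\lambda)I_\Pi(\lambda,f)\,d\lambda .$$
By §2.3.2 and (ii), this constant is $I_{\chi_0}(\zeta_0f)$. Take $\zeta=\zeta_0\zeta'$. ∎

**4.3.2. Factorization.** — Let $S$ be a large finite set of places. Let $f=\Delta_H^{S,*}\Delta_{G'}^{S,*}\bigotimes_vf_v$, where $f_v$ is the unit of the spherical algebra for $v\notin S$, and the $\Delta$'s are the measure constants of [BPC, §2.1.8]. For general $\lambda$,
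$$I_\Pi(\lambda,f)=c_S(\lambda)\prod_{v\in S}I^\flat_{\Pi_{\lambda,v}}(f_v),\qquad c_S(\lambda)=\lim_{s\to1}\frac{L(\frac12,\Pi_\lambda)}{(s-1)^dL^S(s,\Pi_\lambda,\mathrm{As}')}.\tag{4.5}$$
This is the factorization of [BPC, §7.3.2]. We explain why it holds here.

Temperedness is used there only to evaluate the local Rankin–Selberg integrals at $s=0$. We use $Z^\flat$ instead, and keep the complete $L$-function in front.

The other inputs are [BPC, Propositions 4.2.6.1 and 4.2.7.1]. They equate the Petersson product and $J(\xi,\varphi,\lambda)$ with the regularized Euler products of the local forms $\langle\cdot,\cdot\rangle$ and $\beta$. They are first proved on the blocks of $M$ and $L$. That step needs no regularity, since [BPC, Theorem 5.5.1.1] allows any cuspidal $\Pi_i$ when $\lambda_i\ne0$. One then passes to $G$ by local identities and Shahidi's formula for $W(\varphi,\lambda)$. Regularity serves only to ensure that $L^S(s,\pi'\times\pi''^\vee)$ is finite at $1$ for summands $\pi',\pi''$ in different blocks of one factor of $\Pi_\lambda$. This holds for general $\lambda$.

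We use (4.5) to extend $I_\Pi(\lambda,f)$ continuously to all of $i\mathfrak a^*_\Pi$.

## 5. Proof of the conjectures: Eisenstein case

### 5.1. Global comparison of relative characters

**5.1.1.** Keep $S$ and $f$ as in §4.3.2. Let $h$ run over the Hermitian spaces that are unramified outside $S$. Let $\mathfrak X^h$ be the set of representations $\sigma=\Pi_1\boxtimes\dots\boxtimes\Pi_d\boxtimes\sigma_0$ for $U_h$ that have weak base change $\Pi$ and are spherical outside $S$. By §2.1.2, this set is finite, and its members are determined by their components in $S$. Let $f^h=(\Delta^S_{U'_h})^2\bigotimes_vf^h_v$, where $f_v^h$ is a transfer of $f_v$ for $v\in S$ and the spherical unit otherwise.

**Theorem 5.1.1.1.** *For all $\lambda\in i\mathfrak a_\Pi^*$,*
$$\sum_h\sum_{\sigma\in\mathfrak X^h}J_\sigma^h(\lambda,f^h)=|S_\Pi|^{-1}I_\Pi(\lambda,f).$$

*Proof.* Let $\delta(\lambda)$ be the difference of the two sides. It is continuous and $W_\Pi$-invariant.

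Fix a general $\lambda_0$. As in [BPC, §7.1.7], the results [BPLZZ, Theorem 3.19, Proposition 4.8, Lemma 4.12] provide multipliers on $G$ and the $U_h$ with the following properties, none of which involves regularity.

- They preserve transfer.
- They act on $\Pi_\lambda$ and on each $\Sigma_\lambda$ by the same holomorphic function $\mu(\lambda)$, with $\mu(\lambda_0)=1$.
- They kill the contribution of a cuspidal datum, unless one of its unramified twists has the Satake parameters of $\Pi_{\lambda_0}$ at almost all split places.

By §2.1.2, only $\chi_0$ survives on $G$. For a surviving datum on $U_h$, the base change of the relevant twist is $\Pi_{\lambda_0}$. The unitary part of the datum therefore has a discrete Hermitian parameter. The conjugate self-dual summands of $\Pi_{\lambda_0}$ are those of $\Pi_0$, each occurring once, so this parameter is $\Pi_0$. The linear blocks are then the $\Pi_i$, up to a signed permutation. Hence the datum comes from $\mathfrak X^h$.

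Base change between the centers of the enveloping algebras is surjective, and it respects transfer by §2.3.1(b). Taking a product, we get one non-degenerate $\zeta$ that serves in Theorem 4.3.1.1 and in all the relevant instances of Theorem 4.2.1.1.

Apply to the test functions $\zeta$, the multipliers, and a spherical Hecke operator $g$ at split places outside $S$. The equality of the trace formulas becomes
$$\int_{i\mathfrak a_\Pi^*}\hat g(\Pi_\lambda)\,\zeta(\lambda)\mu(\lambda)\delta(\lambda)\,d\lambda=0,$$
where $\hat g$ is the Satake transform. By Stone–Weierstrass, the finite measure $\zeta\mu\delta\,d\lambda$ has zero push-forward to the product of the spherical unitary duals at these places. By §2.1.2, the fibers of this continuous map are the $W_\Pi$-orbits. The measure thus vanishes on $W_\Pi$-stable compact sets. Being invariant, it is zero. Since $\zeta\mu\ne0$ almost everywhere, $\delta=0$. ∎

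### 5.2. Proof of Theorem 1.2.4.1

**5.2.1.** Fix $h$, $\sigma$ and $\varphi$, take $S$ large, and let $\lambda$ be general. Substitute (4.5) into Theorem 5.1.1.1. At each $v\in S$, apply (3.1) to the unique distinguished family in the packet of $\Pi_{\lambda,v}$.

Both sides are now continuous multilinear forms in the local collections of unitary test functions. By §2.3.1(c), they agree on all collections. Take collections supported on the localizations of $h$. Since the product of the constants $\kappa$ is $1$, we obtain
$$\sum_{\sigma'\in\mathfrak X^h}J^h_{\sigma'}(\lambda,f^h)=|S_\Pi|^{-1}c_S(\lambda)\sum_{\Sigma'}\prod_{v\in S}J^\flat_{\Sigma'_v}(f_v^h).$$
Here $\Sigma'$ runs over the packet of $\Pi_{\lambda,S}$ on $U_h(F_S)$, and at most one term on the right is non-zero.

By §2.2.2, the terms on each side are attached to inequivalent irreducible representations. The density theorem separates them, and gives
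$$J_\sigma^h(\lambda,f^h)=|S_\Pi|^{-1}c_S(\lambda)\prod_{v\in S}J^\flat_{\Sigma_{\lambda,v}}(f_v^h).$$
By irreducibility, this is an equality between the underlying sesquilinear forms. The normalized unramified periods equal $1$, so the conversion of measures in [BPC, §7.3.1] turns it into the asserted formula.

Both sides of that formula are continuous in $\lambda$, by §1.2.2, §4.1.2 and Theorem 2.2.3.1. It therefore holds for every $\lambda\in i\mathfrak a^*_\Pi$. ∎

### 5.3. Proof of Theorem 1.2.3.1

**5.3.1.** Assertion 1 means that $\mathcal L(\frac12,\Sigma_\lambda)\ne0$, or equivalently $c_S(\lambda)\ne0$. So 2 implies 1, by Theorem 1.2.4.1.

Conversely, suppose $c_S(\lambda)\ne0$. Then $c_S(\lambda')\neq0$ for some general $\lambda'$. By (4.5), Proposition 3.1.1.1 and §2.3.1(c), some transferable $f$ has $I_\Pi(\lambda',f)\ne0$. Theorem 5.1.1.1 gives a pair $(h,\sigma)$ with non-zero period at $\lambda'$. By Theorem 1.2.4.1, all its local families are distinguished. By Theorem 2.2.3.1, its local periods are then non-zero at $\lambda$ as well. Theorem 1.2.4.1 at $\lambda$ gives assertion 2. ∎

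## 6. Application to Bessel periods

We assume $r>0$ and use the notation of [BPC, §8.1]. Thus $U=U_n\times U_{n+1}$ and $U'=U_n$. The parabolic subgroup $Q_n\subset U_n$ has Levi factor $G_r\times U_m$ and unipotent radical $V_n$, and $\mathcal B'=(N_r\times U_m)V_n$. Let $P\subset U_{n+1}$ be the parabolic subgroup with radical $N$, and put $P'=T_r\mathcal B'$. Here $B_r=T_rN_r$ is the standard Borel subgroup of $G_r$.

### 6.1. The local unfolding integral

**6.1.1.** Fix a place $v$ and a family $\Sigma_z$ on $\mathcal G$. Let $\tau$ be a unitary principal series of $G_r$, with a non-zero Whittaker functional $w$ for $\psi_N|_{N_r}$. Put
$$\tilde\Sigma_z=\mathrm{Ind}_{Q_n\times U_{n+1}}^U(\tau\boxtimes\Sigma_z).$$
These representations belong to a family on $U$.

A *Bessel functional* on $\Sigma_z$ is a continuous form $\ell$ with $\ell\circ\Sigma_z(b)=\psi_{\mathcal B}(b)^{-1}\ell$ for $b\in\mathcal B$. For $\Phi\in\tilde\Sigma_z$, let $\Phi_s$ be the associated section for $\tau|\det|^s$, and put
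$$\mathcal R_s(\ell)(\Phi)=\int_{\mathcal B'\backslash U'}(w\otimes\ell)(\Phi_s(x))\,dx,\qquad\mathcal R=\mathcal R_0 .$$
Define $\mathcal R^\vee$ likewise for the contragredients.

**Lemma 6.1.1.1.** *Let $C\subset\Omega$ be compact, with $|\Re z_i|<\theta$ on $C$, where $0<\theta<\frac12$. The integral converges absolutely for $\Re s>\theta-\frac12$ and is continuous in $\Phi$. The convergence is locally uniform in $s$, and uniform for $z\in C$ and $\ell$ in an equicontinuous set.*

*Proof.* We adapt [BP1, Lemma 7.3.1]. For $a\in T_r$, let $m(a)$ be the maximum of $1$ and of the absolute values of the components of $a_1/a_2,\dots,a_{r-1}/a_r,a_r$. We claim that for every $R$ there is a continuous seminorm $\nu_R$ with
$$|\ell(\Sigma_z(a)\varphi)|\le\nu_R(\varphi)\,\delta_P(a)^{1/2}|\det a|_E^{-\theta}m(a)^{-R}.\tag{6.1}$$
By (2.1) and the usual bound for $\Xi$, matrix coefficients satisfy this inequality for some negative $R$. Let $\bar{\mathcal Q}=U_m\times\bar P$ be the parabolic subgroup of $\mathcal G$ opposite to $U_m\times P$.

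Suppose $v$ is finite. Equivariance under $N$ shows that the left side vanishes unless $m(a)$ is bounded in terms of $\varphi$. For such $a$, the vector $\Sigma_z(a)\varphi$ is invariant under a fixed open compact subgroup of $\bar{\mathcal Q}$. Using an Iwahori factorization, we may replace $\ell$ by its average over a fixed small open subgroup. This average is a smooth vector of $V^\vee$, and (6.1) follows.

Suppose $v$ is Archimedean. A parametrix for a high power $D$ of an elliptic operator on $\bar{\mathcal Q}$ gives
$$1=\Sigma_z(g_1)\Sigma_z(D)+\Sigma_z(g_2),\qquad g_i\in C_c^j(\bar{\mathcal Q}),$$
with $j$ as large as we please. Also $\ell=\ell\circ\Sigma_z(g_0)$ for some $g_0\in C_c^\infty(N)$. Since $g_0*g_i\in C_c^j(\mathcal G)$, the forms $\ell\circ\Sigma_z(g_0*g_i)$ are bounded in any prescribed Sobolev norm of $V^\vee$ once $j$ is large. The coefficients of $\mathrm{Ad}(a^{-1})D$ are bounded by a power of $m(a)$. This proves (6.1) for some negative $R$.

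For $X\in\mathrm{Lie}(N)$ we have
$$\ell(\Sigma_z(a)X\varphi)=-d\psi_N(\mathrm{Ad}(a)X)\,\ell(\Sigma_z(a)\varphi).$$
Applying this repeatedly, with $X$ in the simple root spaces, gives (6.1) for every $R$.

Now use the Iwasawa decomposition for $P'$. On $T_r$, the Whittaker functions of $\tau$ are bounded by $\delta_{B_r}^{1/2}$ up to logarithms. Moreover $(\delta_P\delta_{B_r}\delta_{Q_n})^{1/2}\delta_{P'}^{-1}=|\det|_E^{1/2}$ [BPC, §8.6.1]. We are reduced to
$$\int_{T_r}|\det a|_E^{\frac12+\Re s-\theta}m(a)^{-R}(1+\log\|a\|)^c\,da,$$
which converges for large $R$. ∎

By the uniformity in $\ell$, the lemma applies successively to the two variables of a bilinear form, and to several places.

**6.1.2. Inversion.** — Let $e_r=(0,\dots,0,1)$, and let $P_r\subset G_r$ be its stabilizer. Let $D_r\subset G_r$ be the subgroup of matrices whose first $r-1$ rows are those of the identity. Multiplication identifies $P_r\times D_r$ with an open subset of $G_r$ of full measure. The next lemma refines the non-vanishing argument of [BPC, Proposition 8.6.1.1].

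**Lemma 6.1.2.1.** *Let $f_1\in C_c^\infty(P_r)$ and $f_2\in C_c^\infty(D_r)$. There are continuous linear maps $B_z:\Sigma_z\to\tilde\Sigma_z$, holomorphic in $z\in\Omega$, such that every Bessel functional $\ell$ on $\Sigma_z$ satisfies*
$$\mathcal R(\ell)(B_z\varphi)=\ell(\Sigma_z(f_1)\Sigma_z(f_2)\varphi).$$

*Proof.* An element of $\tilde\Sigma_z$ is determined by its restriction to $U'$. Let $\bar V_n$ be opposite to $V_n$, and fix $f_0\in C_c^\infty(\bar V_n)$ of integral $1$. For $t\in\tau\otimes V$, let $\Phi_t$ be the section supported in $Q_n\bar V_n$ whose value at $\bar u\in\bar V_n$ is $f_0(\bar u)t$. For the appropriate measure on $\bar V_n$,
$$\mathcal R(\ell)(\Phi_t)=\int_{D_r}\int_{N_r\backslash P_r}(w\otimes\ell)\big((\tau\otimes\Sigma_z)(py)t\big)\,c_1(p)c_2(y)\,dp\,dy,$$
where $c_1$ and $c_2$ are positive characters.

By the property of Kirillov models used in §3.1, there is $e\in\tau$ with
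$$c_1(p)\,w(\tau(p)e)=\int_{N_r}f_1(up)\psi_N(u)^{-1}du\qquad(p\in P_r).$$
Define $\Psi\in C_c^\infty(E_v^r,\tau)$ by $\Psi(e_ry)=c_2(y)^{-1}f_2(y)\tau(y)^{-1}e$ for $y\in D_r$, and by zero elsewhere. Write $\Psi(\xi)=\int\hat\Psi(x)\psi(\xi x)^{-1}dx$.

For a column vector $x\in E_v^r$, let $u(x)\in N$ fix the isotropic subspace $X_r=E_v^r$ pointwise and send the anisotropic vector $v_0$ to $v_0+x$. We can choose $u(x)$ polynomial in $x$. Then $\psi_N(gu(x)g^{-1})=\psi(e_rgx)$ for $g\in G_r$. Put
$$t=\int\hat\Psi(x)\otimes\Sigma_z(u(x))\varphi\,dx,\qquad B_z\varphi=\Phi_t.$$
As $\hat\Psi$ is a Schwartz function, this is continuous in $\varphi$ and holomorphic in $z$. By equivariance of $\ell$,
$$(w\otimes\ell)\big((\tau\otimes\Sigma_z)(g)t\big)=w(\tau(g)\Psi(e_rg))\,\ell(\Sigma_z(g)\varphi).$$
Substituting $g=py$ gives the lemma. ∎

### 6.2. Proof of Theorem 2.2.3.1 for $r>0$

**6.2.1.** Let $\tilde\alpha_z^\flat$ be the corank one form on $\tilde\Sigma_z$. It is holomorphic on $\Omega$ by Section 3. The central $L$-factors of $\tilde\Sigma_z$ and $\Sigma_z$ have quotient
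$$\varepsilon_v(z)=L(\tfrac12,\tau\times\Pi_{z,n+1})\,L(\tfrac12,\tau^*\times\Pi_{z,n+1}),$$
where $\Pi_{z,n+1}$ is the second factor of $\Pi_z$. This function has no zero or pole on $\Omega$.

Normalize $w\otimes w^\vee$ to be the local Whittaker period of $\tau$. For imaginary $z$, [BPC, Proposition 8.6.2.1] states that
$$\varepsilon_v(z)\,\tilde\alpha_z^\flat=\nu(G_{r,v})^{-1}(\mathcal R\otimes\mathcal R^\vee)(\alpha_z^\flat),\tag{6.2}$$
where $\nu(G_{r,v})>0$ is a measure constant. The statement there concerns irreducible representations, and the reducible points follow by continuity.

Regard $\varphi\in V$ as a constant element of $\mathcal O(\Omega,V)$, on which $\mathcal G$ acts through the $\Sigma_z$. Apply the theorem of Dixmier–Malliavin [DM] to $P_r$ and then to $D_r$. At a finite place, use small open subgroups instead. We get a finite decomposition
$$\varphi=\sum_i\Sigma_z(f_{1,i})\Sigma_z(f_{2,i})\varphi_i(z),$$
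with $\varphi_i$ holomorphic, and similarly for $\varphi^\vee$. By Lemma 6.1.2.1 and (6.2), for imaginary $z$,
$$\alpha_z^\flat(\varphi,\varphi^\vee)=\nu(G_{r,v})\,\varepsilon_v(z)\sum_{i,j}\tilde\alpha_z^\flat\big(B_{i,z}\varphi_i(z),B^\vee_{j,z}\varphi_j^\vee(z)\big).\tag{6.3}$$
The right side is holomorphic on $\Omega$, which gives the continuation.

In each variable, the resulting map to $\mathcal O(\Omega)$ has closed graph, because its values at imaginary points are continuous. It is therefore separately, and hence jointly, continuous. Equivariance follows by analytic continuation. So does the validity of (6.2) on all of $\Omega$, in view of Lemma 6.1.1.1.

Finally, suppose $\alpha^\flat_{z_0}=0$ for some $z_0\in\Omega$. Then $\tilde\alpha^\flat_{z_0}=0$ by (6.2). By Section 3, $\tilde\alpha^\flat$ vanishes identically, and by (6.3) so does $\alpha^\flat$. ∎

### 6.3. Proof of Theorem 1.3.1.1

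**6.3.1.** We now have what is needed to carry out the reduction of [BPC, §8.8] without temperedness. Let $\tau$ be induced from unitary Hecke characters $\chi_1,\dots,\chi_r$, with the $\chi_i$ and $\chi_i^*$ all distinct. Let $S$ be large, and fix normalized spherical vectors outside $S$. Put $\alpha^\flat_S=\bigotimes_{v\in S}\alpha^\flat_{\sigma_v}$ and
$$C_S(\sigma)=\prod_{i=1}^{n+1}L^S(i,\eta^i)\cdot\frac{L(\frac12,\Pi)}{L^{S}(1,\Pi,\mathrm{As}')}.$$
We must show that the form
$$\mathcal D=\mathcal P_{\mathcal B}\otimes\overline{\mathcal P_{\mathcal B}}-|S_\Pi|^{-1}C_S(\sigma)\,\alpha_S^\flat$$
vanishes on $\sigma_S$.

Let $\mathcal R_{S,s}$ be the unfolding integral over $F_S$, formed with the global Whittaker period of $\tau$. By [BPC, §8.8.1], which does not assume temperedness, we have for large $\Re s$
$$\mathcal P_{U'}(E(\Phi,s))=\gamma(s)\,\mathcal R_{S,s}(\mathcal P_{\mathcal B})(\Phi),\qquad\gamma(s)=\frac{L^S(\frac12+s,\tau\times\Pi_{n+1})}{L^S(1+s,\tau\times\Pi_m)\,L^S(1+2s,\tau,\mathrm{As}^{(-1)^m})}.\tag{6.4}$$
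Here $\Pi=\Pi_m\boxtimes\Pi_{n+1}$. By Lemma 6.1.1.1, this identity continues to $i\mathbb R$. Fix an imaginary $s$ at which $\gamma$ is finite and non-zero, and let $\tilde\sigma$ be induced from $\tau|\det|^s\boxtimes\sigma$. Define $C_S(\tilde\sigma)$ as above, using the leading coefficient of the denominator at $1$.

The parameter of $\tilde\sigma$ has discrete component $\Pi$. Theorem 1.2.4.1 gives
$$|\mathcal P_{U'}(E(\Phi,s))|^2=|S_\Pi|^{-1}C_S(\tilde\sigma)\,\tilde\alpha_S^\flat(\Phi,\Phi).\tag{6.5}$$
Put $\varepsilon_S=\prod_{v\in S}\varepsilon_v$, and let $L^*$ be the leading coefficient of $L^S(\cdot,\tau\times\tau^\vee)$ at $1$. Factoring the $L$-functions gives
$$C_S(\tilde\sigma)=\varepsilon_S\,|\gamma(s)|^2\,C_S(\sigma)/L^*.$$

By [BPC, §§8.2.1, 8.8.3], we have $\prod_{v\in S}\nu(G_{r,v})^{-1}=\Delta_{G_r}^{S,*}$, and the absolute square of the global Whittaker period is $\Delta_{G_r}^{S,*}/L^*$ times the product over $S$ of the local Whittaker periods. The identity (6.2), now valid on $\Omega$, therefore yields
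$$\varepsilon_S\,\tilde\alpha^\flat_S=L^*\,(\mathcal R_{S,s}\otimes\overline{\mathcal R_{S,s}})(\alpha_S^\flat).$$
Substitute the last two identities into (6.5), compare with (6.4), and polarize. We obtain
$$(\mathcal R_{S,s}\otimes\overline{\mathcal R_{S,s}})(\mathcal D)=0.$$
By Lemma 6.1.2.1, $\mathcal D$ vanishes on all pairs of vectors of the form $\sigma_S(f_1)\sigma_S(f_2)\varphi$. These vectors span a dense subspace and $\mathcal D$ is continuous, so $\mathcal D=0$. ∎
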